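# The modular category of a coadjoint orbit: a proof of Drinfeld's conjecture and its converse

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected unipotent group of nilpotence class less than the characteristic $p$. A coadjoint orbit of $G$ determines a modular category of character sheaves and a finite metric Lie ring. Drinfeld conjectured that the Lie ring determines the category, and Datta proved the conjectured formula for the twist for even-dimensional orbits. We compute the associator, the braiding and the twist for every orbit. We also prove that the metric Lie rings arising from groups of class at most $c<p$ are exactly those of square order and class at most $c-1$.

## 1. Introduction

### 1.1. Setting

Let $k$ be algebraically closed of characteristic $p$. Put $\Lambda=\overline{\mathbb Q}_\ell$ with $\ell\ne p$, and fix an embedding $\psi:\mathbb Q_p/\mathbb Z_p\to\Lambda^\times$. All schemes are perfect, and Tate twists are omitted.

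Let $G$ be a connected unipotent group of class at most $c<p$. For commutative $G$ there is nothing to prove, so we assume $2\le c<p$. The Lazard correspondence identifies $G$ with a Lie ring scheme $\mathfrak g$ equipped with the Campbell–Hausdorff product $x\cdot y$.

Fix a point $\chi$ of the Serre dual $\mathfrak g^*$, with orbit $\Omega$ and stabilizer $G_\chi$. Put
$$\Gamma=\pi_0(G_\chi),\qquad \mathfrak p=\operatorname{Log}\Gamma .$$
As sets, $\Gamma=\mathfrak p$.

A *metric Lie ring* is a finite Lie ring of $p$-power order with a quadratic form $q(x)=\frac12B(x,x)$. Here $B$ is a nondegenerate symmetric $\mathbb Q_p/\mathbb Z_p$-valued pairing satisfying $B([x,y],z)=B(x,[y,z])$. The ring $\mathfrak p$ is canonically metric (§2).

### 1.2. Previous results

Boyarchenko and Drinfeld [BD1, BD2] attach to $\Omega$ a minimal idempotent $e\in\mathcal D_G(G)$ and a modular category $\mathcal M_e$. The Fourier–Deligne transform identifies $\mathcal M_e$ with $\operatorname{Rep}\Gamma$, with its usual tensor product but with nontrivial constraints.

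Drinfeld's 2006 conjecture, as recorded in [Da2, §3.3], has two parts.

1. The twist is the action of
$$\widehat q=|\mathfrak p|^{-1}\Big(\sum_{\eta\in\mathfrak p}\psi(q(\eta))\Big)\sum_{z\in\Gamma}\psi(-q(z))\,z .$$
2. The braiding and the associator are also determined by $(\mathfrak p,q)$.

Datta [Da2] proved (1) when $\dim\Omega$ is even. To my knowledge this is the best previous result on the conjecture.

Two related results are known. Datta [Da1] computed the Witt class of $q$. Deshpande [De] proved that the modular categories arising from all unipotent groups form the class $\mathfrak C_p^\pm$, whose positive part consists of the twisted doubles of $p$-groups. His theorem does not express $\mathcal M_e$ through $(\mathfrak p,q)$, and it does not bound the class of a realizing group.

### 1.3. The formulas

Let $\mathfrak f_n$ be the free Lie $\mathbb Z_p$-algebra on $x_1,\dots,x_n$, modulo terms of degree $>c$. For a tuple $a=(a_1,\dots,a_n)\in\mathfrak f_n^n$ put
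$$f_a(x)=\big(e^{\operatorname{ad}a_i(x)}x_i\big)_i .$$
Substitutions with identity linear part are invertible. Hence the tuples form a group $\mathcal T_n$ under
$$(b\circ a)_i=b_i(f_a(x))\cdot a_i(x).$$
Call $a$ *special* if $\sum_i f_a(x)_i=\sum_i x_i$.

Let $j(z)=(e^z-1)/z$. For special $a$, define
$$\kappa_a(x)=\big(j(\operatorname{ad}a_i(x))\,x_i\big)_i,\qquad v(\xi)=a(\kappa_a^{-1}(\xi)).$$
Since $[a_i,j(\operatorname{ad}a_i)x_i]=e^{\operatorname{ad}a_i}x_i-x_i$, we have
$$\sum_i[v_i(\xi),\xi_i]=0. \tag{1}$$
Write $v_i^{(m)}$ for the part of degree $m$, and define a function on $\mathfrak p^n$ by
$$S_a(\eta)=\sum_{m=1}^{c-1}\frac1{m+1}\sum_{i=1}^nB\big(\eta_i,v_i^{(m)}(\eta)\big).$$
All denominators are prime to $p$. Finally, write $B(z,\eta)=\sum_iB(z_i,\eta_i)$, and for $S:\mathfrak p^n\to\mathbb Q_p/\mathbb Z_p$ put
$$\operatorname{Op}(S)=|\mathfrak p|^{-n}\sum_{z,\eta\in\mathfrak p^n}\psi\big(S(\eta)-B(z,\eta)\big)\;z_1\otimes\dots\otimes z_n\in\Lambda[\Gamma]^{\otimes n}.$$
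Completing the square gives $\operatorname{Op}(q)=\widehat q$.

Choose $F=(F_1,F_2)\in\mathcal T_2$ satisfying the first Kashiwara–Vergne equation
$$e^{\operatorname{ad}F_1}x+e^{\operatorname{ad}F_2}y=x\cdot y. \tag{2}$$
A solution is built degree by degree, since every homogeneous Lie polynomial of degree at least $2$ has the form $[A,x]+[A',y]$. The choice does not involve $G$ or $\chi$. Put
$$F^L=\big(F_1(x\cdot y,z)\cdot F_1(x,y),\ \ F_1(x\cdot y,z)\cdot F_2(x,y),\ \ F_2(x\cdot y,z)\big),$$
$$F^R=\big(F_1(x,y\cdot z),\ \ F_2(x,y\cdot z)\cdot F_1(y,z),\ \ F_2(x,y\cdot z)\cdot F_2(y,z)\big).$$
For $a\in\mathcal T_2$ write $a^{21}=(a_2(y,x),a_1(y,x))$. By (2), the following tuples are special:
$$\varphi=F^R\circ(F^L)^{-1},\qquad r=F^{21}\circ(0,x)\circ F^{-1}.$$

### 1.4. New results

**Theorem A.** *For every orbit $\Omega$, the equivalence $\mathcal M_e\simeq\operatorname{Rep}\Gamma$ has a tensor structure under which:*

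- *the associator $(V_1\otimes V_2)\otimes V_3\to V_1\otimes(V_2\otimes V_3)$ is $\operatorname{Op}(S_\varphi)$;*
- *the braiding is $\operatorname{Op}(S_r)$ followed by the flip;*
- *the twist is $\operatorname{Op}(q)=\widehat q$.*

*Moreover, $F$ can be chosen, independently of $(G,\chi)$, so that*
$$\operatorname{Op}(S_r)=\Delta\big(\operatorname{Op}(q/2)\big)\,\big(\operatorname{Op}(-q/2)\otimes\operatorname{Op}(-q/2)\big), \tag{3}$$
*where $\Delta$ is the coproduct of $\Lambda[\Gamma]$.*

Write $\mathcal C(\mathfrak p,q)$ for $\operatorname{Rep}\Gamma$ with these constraints. Theorem A proves both parts of the conjecture as stated above. Drinfeld's own formulas for the braiding and the associator are not given in [Da2], so I have not compared them with these.

**Corollary B.** *The simple objects of $\mathcal M_e$ are indexed by the adjoint orbits $O\subset\mathfrak p$. Their dimensions, their twists and the traces of their double braidings are*
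$$d_O=|O|^{1/2},\qquad\theta_O=\psi(q(O)),\qquad s_{O,O'}=\frac1{d_Od_{O'}}\sum_{\eta\in O,\ \eta'\in O'}\psi(B(\eta,\eta')).$$

**Theorem C.** *Let $2\le c<p$. A metric Lie ring arises from a coadjoint orbit of a connected unipotent group of class at most $c$ if and only if its class is at most $c-1$ and its order is a square. Hence the modular categories of such groups are exactly the categories $\mathcal C(\mathfrak p,q)$ of these rings.*

Several ingredients are borrowed. The comparison of additive and multiplicative convolution comes from [KV] and [BD1, §5]. The formalism of tuples and symmetric solutions of (2) follows [Dr, AT]. The sheaf $T$ and the coordinates in §4, as well as Lemma 2, are Datta's [Da2]. Translation operators like those in §3 are studied in [AD]. The main new steps are Proposition 4, Theorem 5 and the construction in §6.

## 2. Preliminaries

Regard $\chi$ as an extension $0\to\mathbb Q_p/\mathbb Z_p\to\tilde{\mathfrak g}\to\mathfrak g\to0$ of commutative groups, and let $\mathcal L$ be the associated multiplicative local system. A point $u\in\tilde{\mathfrak g}$ over $x$ gives a vector $[u]\in\mathcal L_x$, with $[u+b]=\psi(b)[u]$ for $b\in\mathbb Q_p/\mathbb Z_p$. We identify $\mathcal L_0$ with $\Lambda$ using $[0]$.

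For a connected closed subgroup $\mathfrak h\subset\mathfrak g$, let $\mathfrak h^\perp$ be the closed subgroup of those $x$ for which $(\operatorname{ad}x)^*\chi$ is trivial on $\mathfrak h$. Since $\mathfrak h^*$ represents the functor of extensions, the bracket $\mathfrak h^\perp\times\mathfrak h\to\mathfrak g$ lifts to a morphism into $\tilde{\mathfrak g}$. There is a unique lift vanishing on $\mathfrak h^\perp\times0$, and it is biadditive. In particular, if $\mathfrak r\subset\mathfrak h^\perp$ is a connected subgroup, then $\mathfrak h\subset\mathfrak r^\perp$.

Put $\mathfrak c=\mathfrak g^\perp$, and denote the lift $\mathfrak c\times\mathfrak g\to\tilde{\mathfrak g}$ by $\{x,y\}$. We use the following known facts.

**(K1)** One has $\mathfrak c=\operatorname{Log}G_\chi$ [Da2, Lemma 3]. The functions
$$q(x)=\{x,x\},\qquad B(x,y)=\{x,y\}+\{y,x\}$$
descend to $\mathfrak p=\pi_0(\mathfrak c)$, where $B$ is nondegenerate [Bo, Proposition A.19].

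**(K2)** The Fourier–Deligne transform identifies $\mathcal M_e$ with the equivariant local systems on $\Omega$ [BD1, §5; Da2, Lemma 2]. Thus $V(M)=R\Gamma_c(\mathfrak g,M\otimes\mathcal L)$ lies in degree $0$ and defines an equivalence $\mathcal M_e\to\operatorname{Rep}\Gamma$. An element $\gamma\in G_\chi$ acts through the equivariance of $M$ and the isomorphism $\mathcal L\cong(\operatorname{Ad}\gamma)^*\mathcal L$ that is the identity at $0$.

**(K3)** A nontrivial multiplicative local system on a connected group has zero compactly supported cohomology [Bo, Lemma 9.4].

**(K4)** An automorphism of finite order of an irreducible perfect variety acts trivially on its top compactly supported cohomology. Indeed, any automorphism comes from a radicial map between models of finite type, so it acts by an integer power of $p$. Such a power is a root of unity only if it is $1$.

For $x,y\in\mathfrak c$, uniqueness of lifts gives $\{[x,y],z\}=\{x,[y,z]\}-\{y,[x,z]\}$. So for $x,y,z\in\mathfrak c$,
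$$\{x,[y,z]\}+\{y,[z,x]\}+\{z,[x,y]\}=B([x,y],z). \tag{4}$$
The left side is cyclically symmetric, so $B$ is invariant.

Let $\mathfrak g=\mathfrak g^{[1]}\supset\mathfrak g^{[2]}\supset\cdots$ be the lower central series. The subgroup $\mathfrak g^{[c]}$ is connected and central, so it lies in $\mathfrak c^\circ$. Hence $\mathfrak p$ has class at most $c-1$.

**Lemma 1.** *Let $a$ be special, and let $\xi\in\mathfrak c^n$ have image $\eta\in\mathfrak p^n$. Then $\sum_i\{\xi_i,v_i(\xi)\}=S_a(\eta)$.*

*Proof.* The element $u=v_i^{(c)}(\xi)$ is central and lies in $\mathfrak c^\circ$. So $\{\xi_i,u\}=B(\xi_i,u)-\{u,\xi_i\}=0$, and degree $c$ contributes nothing.

Let $\mathfrak f$ be the untruncated free Lie $\mathbb Z_p$-algebra on the $x_i$, mapped to $\mathfrak c(k)$ by $x_i\mapsto\xi_i$. For homogeneous $u,u'\in\mathfrak f$ of degrees $m,m'$, define
$$\omega(u,u')=m'\{u,u'\}-m\{u',u\}=(m+m')\{u,u'\}-mB(u,u').$$
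This extends to an alternating bilinear map into the $\mathbb Z_p$-module $\tilde{\mathfrak g}(k)$.

By (4), the cyclic sum of $\omega(u,[u',u''])$ vanishes: the two terms of the last expression contribute $\pm(m+m'+m'')B([u,u'],u'')$. So $\omega$ defines a central extension of $\mathfrak f$. It splits because $\mathfrak f$ is free. Therefore $\omega(u,u')$ is a linear function of $[u,u']$.

For $m\le c-1$, equation (1) gives $\sum_i[x_i,v_i^{(m)}]=0$ in $\mathfrak f$. Hence $\sum_i\omega(x_i,v_i^{(m)})=0$, that is,
$$(m+1)\sum_i\{\xi_i,v_i^{(m)}(\xi)\}=\sum_iB(\eta_i,v_i^{(m)}(\eta)).$$
Divide by $m+1<p$ and sum over $m$. ∎

**Lemma 2** (cf. [Da2, Proposition 2]). *There is a connected closed subgroup $\mathfrak h\supset\mathfrak c^\circ$ such that $\mathfrak l=\mathfrak h^\perp$ is a Lie subring and $\mathfrak h$ is an ideal of $\mathfrak l$.*

*Proof.* Among the connected closed subgroups with $\mathfrak h\subset\mathfrak h^\perp$ and $[\mathfrak h^\perp,\mathfrak h]\subset\mathfrak h$, choose one of maximal dimension. The zero subgroup qualifies.

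If $\mathfrak r$ is connected and $[\mathfrak l,\mathfrak r]\subset\mathfrak h$, then $[\mathfrak l,\mathfrak l]\subset\mathfrak r^\perp$. This follows from $\operatorname{ad}[x,x']=\operatorname{ad}x\operatorname{ad}x'-\operatorname{ad}x'\operatorname{ad}x$. Taking $\mathfrak r=\mathfrak h$ shows that $\mathfrak l$ is a subring.

Suppose $[\mathfrak l,\mathfrak l^\circ]\not\subset\mathfrak h$. Let $\mathfrak n$ be the last of the connected groups $[\mathfrak l,\mathfrak l^\circ],[\mathfrak l,[\mathfrak l,\mathfrak l^\circ]],\dots$ not contained in $\mathfrak h$, and put $\mathfrak r=\mathfrak h+\mathfrak n$. Then $[\mathfrak l,\mathfrak r]\subset\mathfrak h$, so $\mathfrak n\subset[\mathfrak l,\mathfrak l]\subset\mathfrak r^\perp$. Also $\mathfrak r\subset\mathfrak h^\perp$ gives $\mathfrak h\subset\mathfrak r^\perp$. Thus $\mathfrak r\subset\mathfrak r^\perp\subset\mathfrak l$ and $[\mathfrak r^\perp,\mathfrak r]\subset\mathfrak r$, contradicting maximality.

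So $[\mathfrak l,\mathfrak l^\circ]\subset\mathfrak h$. Now $\mathfrak r=\mathfrak h+\mathfrak c^\circ\subset\mathfrak l^\circ$ also satisfies $\mathfrak r\subset\mathfrak r^\perp\subset\mathfrak l$ and $[\mathfrak l,\mathfrak r]\subset\mathfrak h$. By maximality $\mathfrak r=\mathfrak h$. ∎

## 3. An invariant functional

Fix $n$. Let $X=\mathfrak g^n\times\mathfrak g^n$, with coordinates $(y,\xi)$, and put
$$w=\sum_i[y_i,\xi_i],\qquad\mathcal E=w^*\mathcal L,\qquad N=n(\dim\mathfrak g+\dim\mathfrak c),\qquad H=H_c^{2N}(X,\mathcal E).$$
We abbreviate $\sum_i\{y_i,\xi_i\}$ to $\{y,\xi\}$. An automorphism of $X$ with a lift to $\mathcal E$ acts on $H$ by push-forward. If the automorphism preserves $w$, it has a *tautological lift*, which is the identity on fibres.

### 3.1. Two decompositions of $H$

For $\gamma\in\mathfrak p^n$ let $\mathfrak c_\gamma$ be the corresponding component of $\mathfrak c^n$. Apply (K3) to the fibres of the two projections $X\to\mathfrak g^n$. This shows that restriction gives isomorphisms
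$$H\cong\bigoplus_{\gamma\in\mathfrak p^n}H_\gamma,\qquad H_\gamma=H_c^{2N}(\mathfrak c_\gamma\times\mathfrak g^n,\mathcal E),$$
$$H\cong\bigoplus_{\eta\in\mathfrak p^n}H'_\eta,\qquad H'_\eta=H_c^{2N}(\mathfrak g^n\times\mathfrak c_\eta,\mathcal E).$$
The sections $s=[\{y,\xi\}]$ and $s'=[-\{\xi,y\}]$ trivialize $\mathcal E$ on $\mathfrak c^n\times\mathfrak g^n$ and $\mathfrak g^n\times\mathfrak c^n$ respectively. So all the summands are lines.

For $z\in\mathfrak c^n(k)$, define two lifted translations:

- $A_z:(y,\xi)\mapsto(y+z,\xi)$, acting on fibres by $[u]\mapsto[u+\{z,\xi\}]$;
- $A'_z:(y,\xi)\mapsto(y,\xi+z)$, acting on fibres by $[u]\mapsto[u-\{z,y\}]$.

The map $A_z$ preserves $s$. For $\xi\in\mathfrak c^n$ we have
$$-\{\xi,y\}+\{z,\xi\}=-\{\xi,y+z\}+B(z,\xi).$$
Hence, by (K4),
$$A_z\text{ acts on }H'_\eta\text{ by }\psi(B(z,\eta)). \tag{5}$$
In particular, the $A_z$ define an action of the additive group $\mathfrak p^n$ on $H$.

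Choose $0\neq\varepsilon_0\in H_0$ and put $\varepsilon_\gamma=A_\gamma\varepsilon_0\in H_\gamma$. These vectors form a basis of $H$. Define $\lambda\in H^*$ by $\lambda(\varepsilon_\gamma)=\delta_{\gamma,0}$.

### 3.2. Invariance of $\lambda$

Put $X_m=(\mathfrak g^{[m]})^{2n}$. Let $\mathcal U$ be the set of automorphisms $f$ of $X$ such that
$$f(u+h)\equiv f(u)+h\pmod{X_{m+1}}\qquad\text{for all }m\ge1,\ u\in X,\ h\in X_m .$$
It is closed under composition. It contains every map of the form
$$u\mapsto u+\text{constant}+\text{a combination of brackets of length}\ge2\text{ in coordinates and constants}.$$

**Lemma 3.** *Every element of $\mathcal U$ has finite order. In particular, $\mathcal U$ is a group.*

*Proof.* Suppose $f\equiv\mathrm{id}\pmod{X_m}$, which always holds for $m=1$. Induction on $i$ gives $f^i(u)\equiv u+i(f(u)-u)\pmod{X_{m+1}}$. If $p^\nu$ kills $\mathfrak g$, then $f^{p^\nu}\equiv\mathrm{id}\pmod{X_{m+1}}$. Repeat until $X_{m+1}=0$. ∎

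**Proposition 4.** *Let $f=(Y(y,\xi),\Xi(y,\xi))\in\mathfrak f_{2n}^{2n}$ have identity linear part. Assume $w\circ f=w$ and $Y(0,\xi)=0$. Then, for the tautological lift, $\lambda\circ f_*=\lambda$.*

The functional $\lambda$ is given by restriction to $\mathfrak c_0\times\mathfrak g^n$, which $f$ need not preserve. The proof finds an $f$-stable subvariety that defines the same functional.

*Proof.* Take $\mathfrak h$ and $\mathfrak l$ from Lemma 2, and put $Z=\mathfrak h^n\times\mathfrak l^n$. By §2, $\mathcal E|_Z$ has a unique section $s_Z$ equal to $1$ on $0\times\mathfrak l^n$.

Apply (K3) to the two projections of $\mathfrak h^n\times\mathfrak g^n$. We get restriction isomorphisms
$$R\Gamma_c(Z,\mathcal E)\xleftarrow{\ \sim\ }R\Gamma_c(\mathfrak h^n\times\mathfrak g^n,\mathcal E)\xrightarrow{\ \sim\ }R\Gamma_c((\mathfrak h\cap\mathfrak c)^n\times\mathfrak g^n,\mathcal E).$$
Since $\mathfrak c^\circ\subset\mathfrak h$, the variety on the right is a union of components of $\mathfrak c^n\times\mathfrak g^n$. The local system is trivial on both outer varieties, so comparing top degrees gives $\dim Z=N$. It also follows that the restriction $H\to H_c^{2N}(Z,\mathcal E)$ is surjective.

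Every monomial of $Y$ contains some $y_i$, and $\mathfrak h$ is an ideal of the subring $\mathfrak l$. So $f(Z)\subset Z$, with equality because $f\in\mathcal U$ has finite order. Each $A'_z$ preserves $Z$ because $\mathfrak c\subset\mathfrak l$. All these maps preserve $0\times\mathfrak l^n$ and act as the identity on the fibres over it. Hence they preserve $s_Z$.

The group they generate therefore acts on $H_c^{2N}(Z,\mathcal E)\cong H_c^{2N}(Z,\Lambda)$ through a subgroup of $\mathcal U$. By Lemma 3 and (K4), the stabilizer of a component of $Z$ acts trivially on the corresponding line. So this is a permutation representation, and it has a nonzero invariant functional. Pulling back gives a nonzero $\lambda'\in H^*$ that is invariant under $f$ and all $A'_z$.

The functional $\lambda$ is also invariant under all $A'_z$, by (K4). Indeed, $A'_z$ preserves $\mathfrak c_0\times\mathfrak g^n$ and the unique section over it that equals $1$ on $y=0$.

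Finally, the $A'_z$ permute the lines $H'_\eta$ transitively. So their invariants in $H^*$ have dimension at most one, and $\lambda$ is a multiple of $\lambda'$. ∎

## 4. The action of a special tuple

Let $M_1,\dots,M_n\in\mathcal D_G(G)$, put $M=M_1\boxtimes\dots\boxtimes M_n$, and let $a\in\mathcal T_n$. Pull back the $G^n$-equivariant structure of $M$ along $x\mapsto(a(x),x)$. This gives an isomorphism $M\to f_a^*M$, which on stalks is the action of $a(x)$.

If $m,m':\mathfrak g^n\to\mathfrak g$ are Lie polynomials with $m'\circ f_a=m$, we obtain an isomorphism in $\mathcal D_G(G)$,
$$\rho_a:m_!M=m'_!f_{a!}M\longrightarrow m'_!M .$$
The cocycle condition for equivariant structures gives $\rho_{b\circ a}=\rho_b\rho_a$.

Now let $a$ be special, let $m=m'=\sum x_i$, and let $M_i\in\mathcal M_e$. The Künneth formula gives $V(m_!M)=\bigotimes_iV(M_i)$. So $V(\rho_a)$ is an automorphism of this vector space, natural in each $M_i$. By (K2), it is the action of a unique element $U_a\in\Lambda[\Gamma]^{\otimes n}$.

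**Theorem 5.** *For every special tuple $a$, one has $U_a=\operatorname{Op}(S_a)$.*

*Proof.* **Step 1: a model.** Let $G$ act on $\mathfrak g\times G$ by $g(x,y)=(e^{\operatorname{ad}g}x,\,g\cdot y)$. The map $\pi(x,y)=-e^{-\operatorname{ad}y}x$ is invariant, so
$$T=\mathrm{pr}_{1!}\pi^*\mathcal L\,[2\dim\mathfrak g+2\dim\mathfrak c]$$
is equivariant. By (K3), the stalk of its Fourier transform at $\chi'$ is
$$R\Gamma_c(\{y:y\chi=\chi'\},\Lambda)[2\dim\mathfrak c].$$
This vanishes off $\Omega$. On $\Omega$ it lies in degree $0$, since $G_\chi^\circ$ is a perfect affine space. Thus $T\in\mathcal M_e$.

On $(\mathfrak g\times G)^n$, replace the coordinates $(x,y)$ by $(y,\xi)$, where
$$\xi_i=j(-\operatorname{ad}y_i)\,x_i .$$
Then $\sum_i(x_i-e^{-\operatorname{ad}y_i}x_i)=w(y,\xi)$, so $V(T)^{\otimes n}=H$.

By construction, $U_a$ acts on $H$ by the tautological lift of
$$\tau:(x,y)\mapsto\big(f_a(x),\,a(x)\cdot y\big).$$
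An element $\gamma\in G_\chi^n$ acts by $\sigma_\gamma:(x,y)\mapsto(e^{\operatorname{ad}\gamma}x,\,\gamma\cdot y)$. Its lift is the identity on the fibres over $\{x=0\}=\{\xi=0\}$.

**Step 2: the $\Gamma^n$-module $H$.** In the coordinates $(y,\xi)$, the map $A_\gamma^{-1}\sigma_\gamma$ lies in $\mathcal U$. It preserves $\mathfrak c_0\times\mathfrak g^n$. It also preserves the section $s$ there, since $s$ is the unique section equal to $1$ on $\xi=0$.

By Lemma 3 and (K4), it follows that $\sigma_\gamma\varepsilon_0=\varepsilon_\gamma$. So $\gamma\mapsto\varepsilon_\gamma$ identifies the left regular representation of $\Gamma^n$ with $H$. Write $U_a=\sum_z u(z)z$. The inverse of $\gamma$ in $\Gamma^n$ is $-\gamma$, so
$$u(-\gamma)=\lambda(\tau_*\varepsilon_\gamma). \tag{6}$$

**Step 3: replacing $\tau$ by a shear.** Put
$$t(y,\xi)=(y+v(\xi),\xi).$$
By (1), $t$ preserves $w$; give it the tautological lift. In the coordinates $(y,\xi)$, both $\tau$ and $t$ are Lie polynomial maps with linear part $(y+a^{(1)}(\xi),\xi)$. So $f=\tau t^{-1}$ has identity linear part and preserves $w$.

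We check that $f$ preserves $y=0$. We have $t^{-1}(0,\xi)=(-v(\xi),\xi)$. Put $x=\kappa_a^{-1}(\xi)$. The $y$-coordinate of this point is $-a(x)$, and $j(\operatorname{ad}a_i(x))x_i=\xi_i$, so its $x$-coordinate is $x$. Applying $\tau$ gives the $y$-coordinate $a(x)\cdot(-a(x))=0$. This is an identity of Lie polynomials.

Proposition 4 now gives
$$\lambda\circ\tau_*=\lambda\circ t_*. \tag{7}$$

**Step 4: the action of the shear.** The map $t$ has finite order and preserves each $\mathfrak g^n\times\mathfrak c_\eta$. There, Lemma 1 gives
$$-\{\xi,y\}=-\{\xi,y+v(\xi)\}+S_a(\eta).$$
So $t$ multiplies $s'$ by $\psi(S_a(\eta))$. By (K4), it acts on $H'_\eta$ by this scalar.

By (5) and Fourier inversion, $t_*=\sum_zu'(z)A_z$, where
$$u'(z)=|\mathfrak p|^{-n}\sum_\eta\psi(S_a(\eta)-B(z,\eta)).$$
Hence $\lambda(t_*\varepsilon_\gamma)=u'(-\gamma)$. By (6) and (7), $u=u'$. ∎

## 5. Proofs of Theorem A and Corollary B

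### 5.1. The three constraints

Recall that $M*M'=(x\cdot y)_!(M\boxtimes M')$. By (2), $\rho_F$ maps this object isomorphically to $(x+y)_!(M\boxtimes M')$. We take as tensor structure
$$J_{M,M'}=V(\rho_F):V(M*M')\to V(M)\otimes V(M').$$
The unit needs no separate treatment, since the tensor product and associator determine it up to unique isomorphism.

*Associator.* The associator of $\mathcal D_G(G)$ identifies both triple products with $(x\cdot y\cdot z)_!(M_1\boxtimes M_2\boxtimes M_3)$. The equivariant structure of $M_1*M_2$ comes from the diagonal action. So $J_{M_1*M_2,M_3}$ is induced by the tuple
$$\big(F_1(x\cdot y,z),\,F_1(x\cdot y,z),\,F_2(x\cdot y,z)\big).$$
The map $J_{M_1,M_2}\otimes1$ is induced by $(F_1(x,y),F_2(x,y),0)$. Lie polynomials commute with simultaneous conjugation, so the composite of these tuples is $F^L$.

In the same way, $(1\otimes J_{M_2,M_3})J_{M_1,M_2*M_3}=V(\rho_{F^R})$. The transported associator is therefore $V(\rho_{F^R}\rho_{F^L}^{-1})=U_\varphi$.

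*Braiding.* Identify $M_2*M_1$ with $(y\cdot x)_!(M_1\boxtimes M_2)$. The braiding of [BD2, §A.5] comes from the identity $xy=(xyx^{-1})x$ and the equivariance of $M_2$. In our notation it is $\rho_{(0,x)}$. The map $J_{M_2,M_1}$ is $V(\rho_{F^{21}})$ followed by the flip. So the transported braiding is $U_r$ followed by the flip.

*Twist.* The twist acts on the stalk at $x$ by $x$ [BD2, §1.5.4]. It is $\rho_a$ for $a=(x)\in\mathcal T_1$. Here $\kappa_a=\mathrm{id}$ and $v(\xi)=\xi$, so $S_a=q$.

Theorem 5 now gives all three formulas.

### 5.2. Formula (3)

For $m\in\mathfrak f_2$ put $I_m=(m,m)$, and for $s\in\mathbb Z_p$ put $D_s=(sx,sy)$. Let $b=(0,x)$ and $r_0=I_{(x+y)/2}\circ D_{-1/2}$. The tuple $r_0$ is special.

The definition of $\circ$ shows that $D_s$ is central and that, for every solution $F$ of (2),
$$b^{21}\circ b=I_{x\cdot y}\circ D_{-1},\qquad F\circ I_{x\cdot y}=I_{x+y}\circ F,\qquad r_0^{21}=r_0,\qquad r_0^2=I_{x+y}\circ D_{-1}.$$
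The map $\iota(F)=r_0^{-1}\circ F^{21}\circ b$ preserves the set of solutions of (2). It is an involution, because
$$\iota^2(F)=r_0^{-2}\circ F\circ b^{21}\circ b=F .$$

The same holds with coefficients in $\mathbb Z/p^\nu$. There the solutions form a torsor under the finite $p$-group of special tuples. Their number is odd, so $\iota$ has a fixed point. By compactness it has a fixed point over $\mathbb Z_p$.

For this $F$ we have $r=r_0$. The tuple $I_{(x+y)/2}$ acts as the one-variable tuple $(x/2)$ does on the additive convolution. Theorem 5 gives $U_{(\pm x/2)}=\operatorname{Op}(\pm q/2)$, and (3) follows. This proves Theorem A. ∎

**Example.** For $c\ge3$, equation (2) has a solution beginning with
$$F_1=-\tfrac14y-\tfrac5{96}[x,y]+\cdots,\qquad F_2=\tfrac14x+\tfrac5{96}[x,y]+\cdots.$$
It gives $r=(y/2,x/2)+\cdots$ and $\varphi=-\frac1{24}([y,z],[z,x],[x,y])+\cdots$. If $\mathfrak p$ has class at most $2$, the higher terms contribute nothing, and
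$$S_r=\tfrac12B(\eta_1,\eta_2),\qquad S_\varphi=-\tfrac1{24}B(\eta_1,[\eta_2,\eta_3]).$$

### 5.3. Proof of Corollary B

Use $B$ to identify adjoint and coadjoint orbits of $\Gamma$. By the orbit method for finite $p$-groups of class $<p$ [BD1, §2], the irreducible representations $V_O$ have characters
$$z\mapsto|O|^{-1/2}\sum_{\eta\in O}\psi(B(z,\eta)).$$

Categorical dimension is a ring homomorphism on the representation ring of $\Gamma$. It is therefore evaluation of characters at some $\gamma\in\Gamma$. It is invariant under duality, so $\gamma$ is conjugate to $\gamma^{-1}$. Since $|\Gamma|$ is odd, $\gamma=1$. Thus categorical dimensions and traces are the ordinary ones.

Fourier inversion shows that the central element $\operatorname{Op}(q)$ acts on $V_O$ by $\psi(q(O))$. It also shows that its trace on $V_O\otimes V_{O'}$ is
$$(d_Od_{O'})^{-1}\sum_{\eta\in O,\ \eta'\in O'}\psi(q(\eta+\eta')).$$
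The double braiding equals $\theta_{V_O\otimes V_{O'}}\,\theta_O^{-1}\theta_{O'}^{-1}$. This gives the formula for $s_{O,O'}$. ∎

## 6. Proof of Theorem C

### 6.1. Necessity

We saw in §2 that $\mathfrak p$ has class at most $c-1$. By Corollary B, the Gauss sum of $\mathcal M_e$ is
$$\sum_Od_O^2\theta_O=\sum_{\eta\in\mathfrak p}\psi(q(\eta)).$$
Its squared absolute value is $|\mathfrak p|$, since $q$ is nondegenerate. By [BD2, §1.7], the Gauss sum of $\mathcal M_e$ equals $\pm p^m$ for an integer $m\ge0$. So $|\mathfrak p|$ is a square.

For the converse, let $(\mathfrak p,q)$ have square order and class at most $c-1$. We construct $\mathfrak g$ from polynomial loops that close up to Frobenius, using a corrected form of the Kac–Moody cocycle $\int B(x,dx')$.

### 6.2. Extension of scalars

Let $W=W(k)$ be the ring of Witt vectors, with Frobenius $\sigma$. We regard $W$-modules of finite length as connected perfect unipotent groups.

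Choose $\nu$ with $p^\nu\mathfrak p=0$, and put
$$\mathfrak m=\mathfrak p\otimes_{\mathbb Z_p}W,\qquad K=p^{-\nu}W/W.$$
Then $B$ extends to a perfect invariant $W$-bilinear pairing $\mathfrak m\times\mathfrak m\to K$ that commutes with $\sigma$. The map $\sigma-1$ is surjective on $\mathfrak m$ and on $K$. Its kernels are $\mathfrak p$ and $K^\sigma\subset\mathbb Q_p/\mathbb Z_p$.

Say that a homomorphism from a connected group to $K$ *lifts* if it equals $(\sigma-1)h$ for a homomorphism $h$ of group schemes. Such an $h$ is unique. We need the following fact.

$(*)$ *A $W$-linear map $\mu:M\to K$, with $M$ of finite length, lifts only if $\mu=0$.*

Indeed, $h$ would vanish on the connected group $\ker\mu$. It would then split the isogeny $\sigma-1$ of the connected group $\mu(M)=p^{-i}W/W$. This forces $i=0$.

**Lemma 6.** *The $W$-Lie algebra $\mathfrak m$ has an ideal $\mathfrak a$ equal to its orthogonal complement $\mathfrak a^\perp$ for $B$.*

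*Proof.* Let $\mathfrak a$ be a maximal isotropic $W$-ideal. The module $E=\mathfrak a^\perp/\mathfrak a$ has even length and no nonzero isotropic $\mathfrak m$-stable submodule.

Put $E'=pE+[\mathfrak m,E]$, and let $E_0\subset E$ be the submodule killed by $p$ and $\mathfrak m$. These are orthogonal, so $E'\cap E_0$ is isotropic and stable, hence zero. By nilpotence, every nonzero stable submodule meets $E_0$ nontrivially. So $E'=0$.

Thus $E$ is a $k$-vector space of even dimension with trivial $\mathfrak m$-action. If it were nonzero, it would contain an isotropic line, since $k$ is algebraically closed. So $E=0$. ∎

The ideal $\mathfrak a$ need not be $\sigma$-stable.

### 6.3. The Lie ring scheme

Put $\mathfrak m_0=\mathfrak m_1=\mathfrak m$ and $\mathfrak m_{i+1}=[\mathfrak m,\mathfrak m_i]$ for $i\ge1$. Then $\mathfrak m_c=0$. By invariance, $B(\mathfrak m_i,\mathfrak m_{i'})=0$ when $i+i'>c$. Define
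$$Q=\bigoplus_{i\ge0}\mathfrak m_it^i\subset\mathfrak m[t],\qquad\Theta=dQ=\bigoplus_{i\ge1}\mathfrak m_it^{i-1}dt,\qquad\Theta_{\mathfrak a}=\Theta\cap\mathfrak a[t]\,dt .$$
Here $Q$ is a Lie algebra, and $\Theta$ and $\Theta_{\mathfrak a}$ are $Q$-modules.

For $x\in Q$ and $\vartheta\in\Theta$, the form $B(x,\vartheta)$ involves only the terms $t^{i-1}dt$ with $i\le c<p$. So we can define
$$\langle x,\vartheta\rangle=\int_0^1B(x,\vartheta)\in K .$$
Integrating $dB(x,x')$ and $dB([x,x'],x'')$ gives
$$\langle x,dx'\rangle+\langle x',dx\rangle=B(x,x')\big|_0^1,\qquad\sum_{\rm cyc}\langle[x,x'],dx''\rangle=B([x,x'],x'')\big|_0^1. \tag{8}$$

Put
$$P=\{x\in Q:x(1)=\sigma x(0)\},\qquad D=\operatorname{Hom}_W(\Theta/\Theta_{\mathfrak a},K),$$
where $Q$ acts on $D$ by $(x\phi)(\vartheta)=-\phi([x,\vartheta])$. Define
$$\mathfrak g_0=\{(x,u,\phi)\in P\times Q\times D:\ u(0)=0,\ u(1)=x(0)\},$$
with bracket
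$$[(x,u,\phi),(x',u',\phi')]=([x,x'],\,[u,u'],\,x\phi'-x'\phi).$$

The conditions at $t=1$ just determine the coefficients of $t$ in $x$ and $u$. So, as additive groups,
$$P\cong\mathfrak m\times\prod_{i\ge2}\mathfrak m_i,\qquad\mathfrak g_0\cong P\times\prod_{i\ge2}\mathfrak m_i\times D. \tag{9}$$
In particular, both are connected. Any product of $c-1$ elements of $Q$ acts as zero on $Q$, $\Theta$ and $D$. So $\mathfrak g_0$ has class at most $c-1$.

For $\mathbf x=(x,u,\phi)$ and $\mathbf x'=(x',u',\phi')$, put
$$\omega(\mathbf x,\mathbf x')=\langle x,dx'\rangle-(\sigma-1)\langle u,du'\rangle+\phi(dx')-\phi'(dx).$$
This is an alternating 2-cocycle. For the first two terms together, this follows from (8): each boundary term for the $x$'s is $\sigma-1$ applied to the boundary term for the $u$'s. For the last two terms, it follows from $d[x,x']=[dx,x']+[x,dx']$.

Let $\mathfrak g=\mathfrak g_0\times K$ be the central extension defined by $\omega$. It is connected of class at most $c$. So $G=\operatorname{Exp}\mathfrak g$ is a connected unipotent group of class at most $c$. Let $\chi\in\mathfrak g^*$ be the extension
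$$\mathrm{id}\times(\sigma-1):\mathfrak g_0\times K\to\mathfrak g,$$
pushed out along $K^\sigma\subset\mathbb Q_p/\mathbb Z_p$.

### 6.4. The stabilizer

A point $(\mathbf x,b)$ lies in $\mathfrak c$ exactly when $\omega(\mathbf x,\cdot):\mathfrak g_0\to K$ lifts. The second term of $\omega$ always lifts. By (9), two conditions remain:

1. the map $\phi'\mapsto\phi'(dx)$ lifts on $D$;
2. the map $\mu\circ d$ lifts on $P$, where $\mu=\langle x,\cdot\rangle+\phi\in\operatorname{Hom}_W(\Theta,K)$.

By $(*)$, condition 1 says that $dx\in\Theta_{\mathfrak a}$.

We claim that condition 2 says that $\mu=\langle z,\cdot\rangle$ for some $z\in\mathfrak p$, which is then unique. For $z\in\mathfrak p$ and $x'\in P$ we have
$$\langle z,dx'\rangle=(\sigma-1)B(z,x'(0)). \tag{10}$$
So these functionals satisfy condition 2. The lift restricts to $B(z,\cdot)$ on the constants $\mathfrak p\subset P$, which determines $z$.

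Conversely, suppose $\mu\circ d=(\sigma-1)h$. The map $d:P\to\Theta$ has kernel $\mathfrak p$, and it is surjective because $\sigma-1$ is surjective on $\mathfrak m$. The restriction $h|_{\mathfrak p}$ takes values in $K^\sigma$, so it equals $B(z,\cdot)$ for some $z\in\mathfrak p$. Then $x'\mapsto h(x')-B(z,x'(0))$ descends to $\Theta$. By (10) it lifts $\mu-\langle z,\cdot\rangle$, which therefore vanishes by $(*)$. This proves the claim.

Suppose $dx\in\Theta_{\mathfrak a}$. Since $\mathfrak a\,dt\subset\Theta_{\mathfrak a}$ and $\mathfrak a=\mathfrak a^\perp$, the functional $\langle z-x,\cdot\rangle$ lies in $D$ exactly when $x(0)-z\in\mathfrak a$. So $\mathfrak c$ is the disjoint union, over $z\in\mathfrak p$, of the sets
$$\mathfrak c_z=\{(x,u,\phi,b)\in\mathfrak g:\ x-z\in\mathfrak a[t],\ \phi=\langle z-x,\cdot\rangle\}.$$
These are cosets of
$$\mathfrak c_0\cong(\mathfrak a\cap\sigma^{-1}\mathfrak a)\times\prod_{i\ge2}(\mathfrak a\cap\mathfrak m_i)\times\prod_{i\ge2}\mathfrak m_i\times K .$$
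This is a product of $W$-modules, so it is connected. Thus $\pi_0(\mathfrak c)\cong\mathfrak p$ as abelian groups.

The points $(z,u,0,b)\in\mathfrak g$ with $z\in\mathfrak p$ form a Lie subring of $\mathfrak c$. It meets every component, as one sees by taking $u=zt$. On this subring the map to $\mathfrak p$ is a Lie homomorphism. So $\pi_0(\mathfrak c)\cong\mathfrak p$ as Lie rings.

It remains to identify the quadratic form. Let $\mathbf x=(z,u,0)$. By (10), the lift of $\omega(\mathbf x,\cdot)$ is
$$\mathbf x'\mapsto B(z,x'(0))-\langle u,du'\rangle .$$
By (8), $\langle u,du\rangle=\frac12B(z,z)$. Therefore
$$\{\mathbf x,\mathbf x\}=B(z,z)-\tfrac12B(z,z)=q(z).$$
So the metric Lie ring of $(G,\chi)$ is $(\mathfrak p,q)$. The last sentence of Theorem C follows from Theorem A. ∎
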